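# Gaussian fluctuations for the stochastic Burgers equation at arbitrary coupling, without an explicit invariant measure, in dimension $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stochastic Burgers equation of van Beijeren, Kutner and Spohn on $\mathbb R^d$, $d\ge3$, driven by a conservative noise that is mollified in space. No formula is known for its invariant measure. We prove that, for every value of the coupling constant, the equation has a unique stationary solution of density zero, and that this solution converges under diffusive scaling to a linear stochastic heat equation with renormalised coefficients. Thus, unlike the KPZ equation, it has no strong coupling phase. The nonlinearity always generates additional noise, and for an explicit class of mollifiers the limit has long-range correlations. The proof combines stochastic characteristics with a self-improving use of Talagrand's inequality.

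## 1 Introduction

A driven diffusive system transports a conserved density under the action of an external field. Van Beijeren, Kutner and Spohn [vBKS85] proposed to describe its fluctuations by the stochastic Burgers equation (SBE)
$$\partial_t\eta=\tfrac12\Delta\eta+\mathfrak w\cdot\nabla\eta^2+\operatorname{div}\xi,\tag{1.1}$$
where $\mathfrak w\in\mathbb R^d$ and $\xi$ is an $\mathbb R^d$-valued space-time white noise. For $d\ge3$ the nonlinearity is irrelevant by power counting, and the large-scale fluctuations are predicted to be Gaussian whatever the microscopic details [JS86].

For the asymmetric exclusion process this prediction was proved in [LY97, CLO01]. Cannizzaro, Gubinelli and Toninelli [CGT24] proved it for a regularisation of (1.1) chosen to preserve the white noise measure, and also treated $d=2$ at weak coupling. In $d=2$ at fixed coupling, Yau's $(\log t)^{2/3}$ law [Yau04] has since been sharpened to central limit theorems for the SBE [CMT25], for general fluxes [CKM26] and for exclusion [Mou26]. All these works analyse the generator in the $L^2$ space of an explicit product or Gaussian invariant measure.

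Such a measure is exceptional. A generic driven system, such as the lattice gas of [KLS84], has an unknown stationary state, whose correlations are expected to decay like $|x|^{-d}$ [GLMS90, ELS96]. The non-explicit case is the last open problem raised in [CGT24, Section 1.2]. Stationary solutions of randomly forced Burgers-type equations have been constructed in [BCK14, DGR21, DDGLR22] for $d=1$, and in [Dun19] for the vector equation. We know of no scaling limit for a driven diffusive system in $d\geq 2$, at arbitrary drive, whose invariant measure is not explicit.

Power counting alone does not settle this case. The KPZ equation has the same power counting, and in $d\ge3$ it undergoes a phase transition as the coupling grows [MSZ16]. An explicit invariant measure excludes such a transition from the outset. Without one, it has to be excluded by the dynamics. We do so here in all super-critical dimensions.

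### 1.1 The equation and main result

We keep the nonlinearity and mollify the noise. Let $\varrho\in C_c^\infty(\mathbb R^d;\mathbb R^{d\times d})$, put $\bar\varrho=\int\varrho$, and consider
$$\partial_t\eta=\tfrac12\Delta\eta+\mathfrak w\cdot\nabla\eta^2+\operatorname{div}(\varrho*\xi)\qquad\text{on }\mathbb R\times\mathbb R^d.\tag{1.2}$$
Convolutions are always in space. We assume only that the forcing in (1.2) is not identically zero.

A continuous random field is *tempered* if its suprema over unit space-time cubes are bounded in every $L^p$, $p<\infty$, uniformly in the cube.

**Definition 1.1.** A *stationary solution* is a tempered solution $\eta$ of (1.2), smooth in space, such that the law of $(\eta,\xi)$ is invariant under space-time translations and the averages of $\eta(0,\cdot)$ over $[-R,R]^d$ tend to $0$ in probability as $R\to\infty$.

Other densities reduce to density zero by a Galilean transformation. Set $\eta^\varepsilon(t,x)=\varepsilon^{-d/2}\eta(t/\varepsilon^2,x/\varepsilon)$.

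**Theorem 1.2.** *Let $d\ge3$. For every $\mathfrak w\ne0$ and every $\varrho$ as above, (1.2) has an almost surely unique stationary solution, and it is an adapted function of $\xi$. There are a positive definite matrix $\mathsf D$ and a constant $\sigma>0$ such that, as $\varepsilon\to0$, $\eta^\varepsilon$ converges to the centred stationary Gaussian solution of*
$$\partial_t\eta^0=\tfrac12\nabla\cdot\mathsf D\nabla\eta^0+\operatorname{div}(\Sigma^{1/2}\xi),\qquad \Sigma=\bar\varrho\bar\varrho^{\,T}+\sigma^2\,\mathfrak w\mathfrak w^T,\tag{1.3}$$
*given by the stochastic convolution. Precisely, for $t_1,\dots,t_n\in\mathbb R$ and $\varphi_1,\dots,\varphi_n\in C_c^\infty(\mathbb R^d)$, the vector $(\langle\eta^\varepsilon(t_i),\varphi_i\rangle)_{i\le n}$ converges in law and with all its moments.*

*Moreover, $v\cdot\mathsf Dv=|v|^2$ for $v\perp\mathfrak w$, and $\mathfrak w\cdot\mathsf D^{-1}\mathfrak w\le|\mathfrak w|^2$.*

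No smallness or symmetry is assumed. As in [CGT24], the nonlinearity survives in the limit as an additional noise in the direction $\mathfrak w$. It does so even if $\bar\varrho=0$, when the limit of the linear equation is zero.

In contrast with [CGT24], $\Sigma$ and $\mathsf D$ need not be proportional. The equal-time covariance of $\eta^0$ has Fourier multiplier $(\mathsf k\cdot\Sigma\mathsf k)/(\mathsf k\cdot\mathsf D\mathsf k)$. Since $\Sigma\ne0$, we obtain the following.

**Corollary 1.3.** *Suppose that the quadratic form $\bar\varrho\bar\varrho^{\,T}$, restricted to $\mathfrak w^\perp$, is not a positive multiple of the identity. Then, for every $|\mathfrak w|>0$, the equal-time covariance of $\eta^0$ is, away from the origin, a nonzero homogeneous function of degree $-d$.*

These are the long-range correlations predicted in [GLMS90].

### 1.2 Open problems

- We prove convergence of finite-dimensional distributions. Tightness in $C([0,T],\mathcal S')$ is not addressed.
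- We use Galilean invariance, and the fact that the flux has a fixed direction. General fluxes and particle systems require further ideas.
- For $d=2$ the basic estimate, Lemma 2.3, loses a power of the scale, and the method gives no limit theorem.

### 1.3 Idea of the proof

Rotate so that $\mathfrak w=|\mathfrak w|e_1$, set $u=-2|\mathfrak w|\eta$, and absorb the constant into $\varrho$. The equation becomes
$$\partial_tu=\tfrac12\Delta u-\tfrac12\partial_1u^2+k*\xi,\qquad k_j=\sum_i\partial_i\varrho_{ij}.\tag{1.4}$$
We work with (1.4) from now on.

We write $u=z+\partial_1h$, where $z$ solves the linear equation. The height $h$ solves a viscous Hamilton–Jacobi equation whose characteristics are driven only in the direction $e_1$. Their other $d-1$ coordinates are exactly Brownian, at any coupling. It follows that the noise of age about $\tau$ contributes at most roughly $\tau^{(3-d)/2}$ to the variance of $h$.

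For $d=3$ this bound is marginal. We improve it by a cycle of three implications.

1. Talagrand's inequality gains a logarithm in the fluctuations of local averages of $h$.
2. If these fluctuations are small, concavity allows us to replace the transition kernel of the characteristics by its expectation. The latter is smooth by Galilean invariance.
3. Iterating this replacement over scales shows that the characteristics also spread in the direction $e_1$. This reduces the influence of the noise on $h$.

The cycle closes and yields a power-law gain. The same kernel governs the linearised equation, so homogenisation then identifies the Malliavin derivative of $u$, and the Clark–Ocone formula gives the theorem.

Several ingredients are borrowed. Step 1 uses the inequality of [Tal94] in its Gaussian form [Cha14], with the averaging idea of [BKS03]; see [MN12] for Hamilton–Jacobi equations. Multiscale improvements of variance bounds for first passage percolation appear in [BSS26, AB26]. The use of shear invariance to control characteristics is familiar from [BCK14], and our dyadic martingale decomposition is in the spirit of [MW00]. Lemma 3.1 is the ordering argument of [Lig76, DGR21], and Lemma 3.4 is a large-scale regularity estimate of the type introduced in [AL87]. Deriving fluctuations by homogenising a linearised equation goes back to [NS97]; see [GRZ18] for the use of the Clark–Ocone formula.

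### Organisation of the article

Section 2 introduces the characteristics and proves the main estimate, Theorem 2.5. Section 3 constructs the stationary solution, identifies $\mathsf D$ and $\Sigma$, and proves Theorem 1.2. Two technical proofs are in Appendix A.

### Notations and Wiener space analysis

We write $x=(x_1,x')$ and $[t,x]=3+|t|+|x|$. The Gaussian densities of covariance $t\,\mathrm{Id}$ on $\mathbb R^d$ and $\mathbb R^{d-1}$ are $p_t$ and $p'_t$. The uniform probability measure on $[-\ell,\ell]^d$ is $\mu_\ell$, and $\mu_0$ is the Dirac mass. We set
$$K(x)=\int_{-\infty}^{x_1}k(a,x')\,da,\qquad \|F\|_*=\|F\|_\infty+\sup_{x'}\int|\partial_1F|\,dx_1,$$
and $K_y=K(\cdot-y)$, $k_y=k(\cdot-y)$.

The symbols $\mathbb P$, $\mathbb E$ and $\|\cdot\|_p$ refer to the noise, whose filtration is $(\mathcal F_s)$. The Malliavin derivative $DF=(D_{s,y}F)$ takes values in $\mathfrak H=L^2(\mathbb R^{1+d};\mathbb R^d)$. We use the Gaussian Poincaré inequality and the Clark–Ocone formula [Bog98, Nua06]: for $F\in\mathbb D^{1,p}$, $p\geq2$,
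$$\|F-\mathbb EF\|_p\le C\sqrt p\,\big\||DF|_{\mathfrak H}\big\|_p,\qquad F-\mathbb EF=\iint\mathbb E[D_{s,y}F\,|\,\mathcal F_s]\cdot\xi(ds,dy).\tag{1.5}$$
The following form of Talagrand's inequality is proved in Appendix A.

**Lemma 1.4.** *Let $p\ge2$ and let $Z\in\mathbb D^{1,2p}$ have median zero. Suppose $DZ=\mathsf g+\mathsf r$, with $\mathbb P(\mathsf g(s,y)\ne0)\le\pi\le\frac12$ for almost every $(s,y)$. Then*
$$\|Z\|_{2p}^2\le C_p\Big(\frac{\||\mathsf g|_{\mathfrak H}^2\|_p}{\log(1/\pi)}+\big\||\mathsf r|_{\mathfrak H}^2\big\|_p\Big).$$

We use interior parabolic estimates freely. In particular, if $\pm\partial_t\psi=\frac12\Delta\psi+\partial_1(b\psi)$ on a cube of side $3$, then a Hölder norm of $\psi$ on the concentric unit cube is at most $C(1+\sup|b|)^C\|\psi\|_{L^1}$. The polynomial dependence on $b$ follows by scaling.

## 2 The equation and its characteristics

In this section we add a damping $\kappa\in(0,1]$. Constants do not depend on $\kappa$ unless indicated.

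### 2.1 The height function

Let $z$ be the stationary Gaussian solution of $\partial_tz=(\frac12\Delta-\kappa)z+k*\xi$, and let
$$\mathcal Z=1+\sup_{t,x}\frac{|z|+|\partial_1z|}{\log^{1/2}[t,x]}.$$
A Fourier computation and Gaussian concentration give
$$\|\nabla^np_r*z(t,x)\|_2\le C_n(1+r)^{-d/4},\qquad\|\mathcal Z\|_p\le C\sqrt p.\tag{2.1}$$
Consider
$$\partial_th=(\tfrac12\Delta-\kappa)h-\tfrac12u^2,\qquad u=z+\partial_1h.\tag{2.2}$$
Then $u$ solves (1.4) with the additional term $-\kappa u$.

The *characteristic* from $(t,x)$ is the diffusion
$$dY_r=-u(t-r,Y_r)e_1\,dr+dB_r,\qquad Y_0=x,$$
where $B$ is a Brownian motion independent of $\xi$. We call $r$ the *lag*. We write $\mathbf P_{t,x}$, $\mathbf E_{t,x}$ for the law of $Y$ given $\xi$. Fields inside $\mathbf E_{t,x}\int\cdots dr$ are evaluated at $(t-r,Y_r)$. Put
$$P_{s,t}F(x)=\mathbf E_{t,x}F(Y_{t-s}),\qquad\bar P_TF=\mathbb E\,P_{0,T}F,\qquad A_{t,x}(\tau)=\mathbf E_{t,x}\int_0^\tau u^2\,dr.$$
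Two facts will be used constantly. The transverse component is $Y'=x'+B'$. And $P_{s,t}$ preserves monotonicity in $x_1$, by one-dimensional comparison for fixed $B$.

Let $\mathcal M=\partial_t-\frac12\Delta+u\partial_1+\kappa$. By Itô's formula, for $F$ and $\mathcal MF$ of polynomial growth,
$$F(t,x)=e^{-\kappa\tau}\mathbf E_{t,x}F(t-\tau,Y_\tau)+\mathbf E_{t,x}\int_0^\tau e^{-\kappa r}\mathcal MF\,dr.$$
If $(h^*,u^*)$ solves (2.2) with $z^*$ in place of $z$, then
$$\mathcal M(h^*-h)=-u\,(z^*-z)-\tfrac12(u^*-u)^2.\tag{2.3}$$

We shall need small perturbations of $h$. Call $(T,f)$ *admissible* if $T\ge3$, the function $f$ is deterministic and smooth with bounded derivatives, and
$$\|f\|_\infty\le\delta_T:=\tfrac1{30}(\log T)^{-1/16}.$$
Let $h^f$ equal $h$ before time $-T$, and solve (2.2) afterwards with initial datum $h(-T)+f$. All associated objects carry the superscript $f$. The case $f=0$ is included.

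**Lemma 2.1.** *Almost surely, (2.2) has a unique solution on $\mathbb R^{1+d}$ with $|h|+|u|=O(\log[t,x])$. It is a translation-covariant adapted function of $\xi$, with $h\le0$ and $|h|+|u|\le C_\kappa\mathcal Z^3\log[t,x]$. The field $h^f$ is well defined in the same class. It lies in every $\mathbb D^{1,p}$, and for $s<t$*
$$D_{s,y}h^f(t,\cdot)=e^{-\kappa(t-s)}\big(P^f_{s,t}K_y-p_{t-s}*K_y\big).\tag{2.4}$$

The proof is in Appendix A. A direct computation gives
$$\mathcal Mh=\tfrac12u^2-uz,\qquad\mathcal M\,\partial_1h=-u\,\partial_1z.$$
Apply Itô's formula to the second identity and average over $\tau\in[0,1]$. This yields
$$|u(t,x)|\le|z(t,x)|+\mathbf E_{t,x}\int_0^1\big(|u|+|z|+|u\,\partial_1z|\big)dr.\tag{2.5}$$
Put $\tilde h=h-\mathbb Eh$. Since $\mathbb Eh\le0$, the first identity gives $(\mathcal M-\kappa)\tilde h\ge\frac14u^2-z^2-\kappa\tilde h$. The same holds for $h^f-\mathbb Eh$, and $|h^f-h|\le\|f\|_\infty$ by (2.3) and its counterpart with the two solutions exchanged. Hence
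$$\tfrac14A^f_{t,x}(\tau)\le\mathbf E^f_{t,x}\Big[\int_0^\tau(z^2+\kappa|\tilde h|)\,dr+|\tilde h(t-\tau,Y_\tau)|\Big]+|\tilde h(t,x)|+1+\kappa\tau.\tag{2.6}$$

**Lemma 2.2.** *Let $(T,f)$ be admissible and $\delta=\|f\|_\infty$. Then*
$$\big|h^f(0,\cdot)-h(0,\cdot)-e^{-\kappa T}P_{-T,0}f\big|\le\delta^2.$$
*From any starting point, every path functional $F$ with values in $[0,1]$ satisfies*
$$|\mathbf E^fF-\mathbf EF|\le\delta,\qquad\mathbf E^fF\le2(\mathbf EF)^{9/10}.$$

*Proof.* Let $g=h^f-h$ and $w=\partial_1g$. After time $-T$ we have $\mathcal Mg=-\frac12w^2$, so
$$(\mathcal M-\kappa)g^2=-gw^2-2\kappa g^2-|\nabla g|^2\le-\tfrac12w^2.$$
Thus $\mathbf E\int w^2dr\le2\delta^2$ from every starting point. This gives the first claim. By Girsanov's theorem it also gives $\mathrm{Ent}(\mathbf P|\mathbf P^f)\le\delta^2$, and Pinsker's inequality yields the second.

By Khasminskii's lemma, $\mathbf E\exp(\frac1{4\delta^2}\int w^2dr)\le2$. By Cauchy–Schwarz, the Girsanov density $\mathcal D$ satisfies
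$$\mathbf E\mathcal D^{10}\le\Big(\mathbf E\,e^{190\int w^2dr}\Big)^{1/2}\le2.$$
Hölder's inequality gives the last claim. ∎

The central quantity is the influence of the noise at lags of order $\tau$:
$$\mathfrak e^f_\ell(\tau)=\int_\tau^{2\tau}\!\!\int\big|D_{-r,y}\langle h^f(0),\mu_\ell\rangle\big|^2\,dy\,dr,\qquad\mathfrak e^f=\mathfrak e^f_0.$$
The admissible class is translation invariant. By Jensen's inequality, a bound on $\|\mathfrak e^f(\tau)\|_p$ that holds for all admissible pairs therefore also holds for $\|\mathfrak e^f_\ell(\tau)\|_p$. Write $A^f_\ell=\int A^f_{0,x}\,\mu_\ell(dx)$.

**Lemma 2.3.** *For $\tau\ge1$,*
$$\mathfrak e^f_\ell(\tau)\le Ce^{-2\kappa\tau}(\tau\vee\ell^2)^{-(d-1)/2}\sqrt{\tau A^f_\ell(2\tau)}.$$
*The corresponding integral over lags in $[0,1]$ is at most $C(1\vee\ell)^{-2}A^f_\ell(1)^{1/2}$.*

*Proof.* Let $\psi_r$ be the density of the perturbed characteristic started from $\mu_\ell$ at time $0$. Put $b_r=u^f(-r,\cdot)$ and
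$$\Phi_r(x)=\int_{-\infty}^{x_1}(\psi_r-p_r*\mu_\ell)(a,x')\,da.$$
The Fokker–Planck equation and (2.4) give
$$\partial_r\Phi=\tfrac12\Delta\Phi+b\psi,\qquad\Phi_0=0,\qquad D_{-r,y}\langle h^f(0),\mu_\ell\rangle=-e^{-\kappa r}\langle\Phi_r,k_y\rangle.\tag{2.7}$$
The densities $\psi_r$ and $p_r*\mu_\ell$ have the same transverse marginal, and this marginal dominates $|\Phi_r|$. Therefore
$$\|\Phi_r\|_{L^\infty}\le C(r\vee\ell^2)^{-(d-1)/2},\qquad\|\Phi_r\|_{L^1}\le\int_0^r\|(b\psi)_a\|_{L^1}\,da\le\sqrt{rA^f_\ell(r)}.$$
The energy identity for (2.7) gives
$$\int_\tau^{2\tau}\|\nabla\Phi_r\|_{L^2}^2\,dr\le\|\Phi_\tau\|_{L^\infty}\|\Phi_\tau\|_{L^1}+2\int_\tau^{2\tau}\|\Phi_r\|_{L^\infty}\|(b\psi)_r\|_{L^1}\,dr.$$
Since $k$ is a divergence, $\int|\langle\Phi_r,k_y\rangle|^2dy\le C\|\nabla\Phi_r\|^2_{L^2}$. This proves the first claim. For $r\le1$, combine the $L^1$ bound with $|\langle\Phi_r,k_y\rangle|\le C(1\vee\ell)^{-2}$. ∎

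Next we record the consequences of Galilean invariance. Let $\chi_T(t,x)=\mathbf E_{t,x}[Y_T^1-x_1]$, and let $\nu_T$ be the law of $Y_T-x$ averaged over $\xi$.

**Lemma 2.4.** *Let $1\le T\le1/\kappa$. Then $\nu_T$ is centred, and*
$$\mathrm{Ent}\big(\nu_T\,|\,\nu_T(\cdot+ae_1)\big)\le e^{\kappa T}\frac{a^2}{2T},\qquad\|\partial_1\bar P_TF\|_\infty\le\frac{2\|F\|_\infty}{\sqrt T}.$$
*If $\square$ is a spatial unit cube, then*
$$\Big\|\sup_\square|\chi_T(t,\cdot)|\Big\|_p\le C\sqrt T\Big(\sqrt p+\Big\|\sup_\square|\tilde h(0,\cdot)|\Big\|_p\Big).$$

*Proof.* For $v\in\mathbb R$ and $t\ge0$, put $v_t=ve^{-\kappa t}$ and $a_t=\int_0^tv_s\,ds$. Put $a_t=0$ for $t<0$. Let $\hat z,\hat h,\hat u$ be built from the white noise $\xi(t,x+a_te_1)$. Let $g$ solve
$$\partial_tg=(\tfrac12\Delta-\kappa)g-v_t\,\hat z(t,x-a_te_1),\qquad g(0)=0.$$
Then $\partial_1g=\hat z(t,x-a_te_1)-z$. One checks that, for $t\ge0$,
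$$h^*(t,x)=\hat h(t,x-a_te_1)+g(t,x)+v_tx_1-\tfrac12v_ta_t$$
solves (2.2) with the original $z$ and with datum $h(0)+vx_1$. Its velocity is $u^*=\hat u(t,x-a_te_1)+v_t$. With $w=u^*-u$, identity (2.3) yields
$$\tfrac12\mathbf E_{T,x}\int_0^Te^{-\kappa r}w^2dr=v_T\chi_T(T,x)+\tfrac12v_Ta_T+h(T,x)-\hat h(T,x-a_Te_1)-g(T,x).$$

The left side is nonnegative. Take $v=\pm T^{-1/2}$. By (2.1), the Gaussian field $g(T,\cdot)$ and its derivatives have bounded variances. The bound on $\chi_T$ follows.

Taking expectations and letting $v\to0^\pm$ gives $\mathbb E\chi_T=0$. It then gives $\mathbb E\mathbf E\int_0^Tw^2dr\le va_T$ for every $v$. The averaged law of the displacement under $u^*$ is $\nu_T$ shifted by $-a_Te_1$. Girsanov's theorem and convexity bound the relative entropy by $\frac12va_T\le e^{\kappa T}a_T^2/(2T)$. Pinsker's inequality gives the gradient bound. ∎

For $d=3$, Lemma 2.3 alone gives no decay in $\tau$. The main result of this section is that decay nevertheless holds.

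**Theorem 2.5.** *There is $c_0=c_0(d)\in(0,1)$ such that $\|\mathfrak e^f(\tau)\|_p\le C_p\tau^{-c_0}$ for all $p\geq1$, $\tau\ge1$, $\kappa\in(0,1]$ and all admissible $(T,f)$.*

### 2.2 A priori estimates

Fix $\alpha\ge1$ and put $q=C_*\alpha$, where $C_*=C_*(d)$ is chosen in Section 2.4. Let $N\ge3$ be the smallest number such that
$$\mathbb E\big[(1\wedge\mathfrak e^f(\tau))^q\big]\le(N/\tau)^\alpha\qquad\text{for all }\tau\ge1\text{ and all admissible }(T,f).\tag{2.8}$$
Our aim is to bound $N$ independently of $\kappa$.

From now on, multiplicative constants may depend on $d$, $\varrho$ and $\alpha$, but never on $\kappa$, $N$ or $(T,f)$. "Large" means larger than such a constant. Constants denoted $C$ in exponents depend on $d$ only. A quantity is *negligible* at scale $\tau$ if it is at most $C_m\tau^{-m}$ for every $m$.

Put
$$\mathcal H=1+\sup_{t,x}\frac{|\tilde h|}{[t,x]^{1/4}},\qquad\mathcal K=\mathcal Z^3+\mathcal H^{4/3}.$$
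By Lemma 2.1, $\mathcal K$ has finite moments for each $\kappa$.

Let $\tau\ge1$, $R=[t,x]+\tau$ and $A=A^f_{t,x}(\tau)$. For $r\le\tau$ we have $\mathbf E^f[t-r,Y_r]\le C(R+A)$. So (2.6) and Jensen's inequality give
$$A\le C\tau\mathcal Z^2\log(R+A)+C(1+\kappa\tau)\mathcal H(R+A)^{1/4}.$$
Hence $A\le C\mathcal K\big(\tau\log R+(1+\kappa\tau)^{4/3}R^{1/4}\big)$. By (2.5) and Lemma 2.3,
$$|u(t,x)|\le C\mathcal K\,[t,x]^{1/4},\qquad\mathfrak e^f(\tau)\le Ce^{-\kappa\tau}\big(\mathcal K\log(2+\tau)\big)^{1/2}.\tag{2.9}$$
In particular, $N$ is finite.

**Lemma 2.6.** *For all $p\ge1$, $\|\mathcal K\|_p\le C(p+\log N)^5$.*

*Proof.* We may assume $p\ge q\vee8(d+1)$. Write $\mathfrak e=(1\wedge\mathfrak e)(1\vee\mathfrak e)$ and use (2.8) and (2.9):
$$\|\mathfrak e^0(\tau)\|_p\le C\,(1\wedge N/\tau)^{1/(2p)}\log^{1/2}(2+\tau)\,\|\mathcal K\|_p^{1/2}.$$
Summing over dyadic $\tau$ and applying (1.5), we get
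$$\|\tilde h(0,0)\|_{2p}\le C(p+\log N)^{5/4}\|\mathcal K\|_p^{1/4}.$$

Put $\mathcal K'=\mathcal K^2+\mathbb E\mathcal K^2$. The function $(\partial_t-\frac12\Delta)\tilde h=-\kappa\tilde h-\frac12(u^2-\mathbb Eu^2)$ is bounded by $C\mathcal K'[t,x]^{1/2}$. By the interior $\frac12$-Hölder estimate, $\tilde h$ oscillates by at most $1$ on the ball of radius $c/(\mathcal K'^2[t,x])$ around $(t,x)$. Therefore
$$\mathcal H\le2+C\mathcal K'^{\,(d+1)/p}\Big(\iint|\tilde h|^{2p}\,[t,x]^{-d-2}\,dt\,dx\Big)^{1/(2p)}.$$
Hölder's inequality with $\frac3{4p}=\frac1{4p}+\frac1{2p}$ gives $\|\mathcal H\|_{4p/3}\le2+C\|\mathcal K\|_p^{1/4}\|\tilde h(0,0)\|_{2p}$. With (2.1), we conclude that
$$\|\mathcal K\|_p^{3/4}\le C(p+\log N)^{5/4}\|\mathcal K\|_p^{1/2}.\qquad∎$$

Let $\tau\ge N^{1/8}$ be large. Put $\Lambda=\log\tau$ and $\lambda(t,x)=\log(\tau+|t|+|x|)$. Let $\mathcal G_\tau$ be the event on which:

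- $|z|\le\lambda^{2/3}$ and $|u|+|\tilde h|\le\lambda^{11}$ everywhere;
- $|\chi_T|\le\lambda^{11}\sqrt T$ on $\mathbb Z\times\mathbb R^d$, for all dyadic $T\in[1,\tau^2\wedge\kappa^{-1}]$.

Then $\mathbb P(\mathcal G_\tau^c)$ is negligible. To see this, sum over unit cubes, using stationarity, the Gaussian tails of $z$, and Lemmas 2.4 and 2.6 with $p=\lambda^2$.

**Lemma 2.7.** *On $\mathcal G_\tau$, for all admissible pairs and all $|t|,|x|\le\tau^3$:*

1. *$A^f_{t,x}(r)\le C\Lambda^{4/3}r+C(1+\kappa r)\Lambda^{11}$ for $r\le\tau^2$.*
2. *Outside an event of negligible $\mathbf P^f_{t,x}$-probability,*
$$|Y_r-Y_{r'}|\le\Lambda^{20}(1\vee|r-r'|)^{1/2}\qquad\text{for all }r,r'\le\tau^2\wedge(\Lambda^3/\kappa).$$

*Proof.* By (2.6) and Jensen's inequality,
$$A\le Cr\log^{4/3}(\tau^4+A)+C(1+\kappa r)\log^{11}(\tau^4+A).$$
This forces $A\le\tau^4$ and proves (1).

For (2), Lemma 2.2 allows us to take $f=0$. Put $p=\Lambda^2$. Since $|u|\le\lambda^{11}$, the supremum of $\lambda$ along the path has $L^p(\mathbf P)$-norm at most $C\Lambda$.

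Consider dyadic intervals $I$ of lags, counted from the first integer time, with $1\le|I|\le\tau^2\wedge\kappa^{-1}$. Let $\Delta_I$ be the increment of $Y^1$ over $I$, and $m_I$ its conditional expectation at the start of $I$. Then $m_I$ is a value of $\chi_{|I|}$, so $\|m_I\|_{L^p(\mathbf P)}\le C\Lambda^{11}|I|^{1/2}$. With $I^\pm$ the two halves of $I$,
$$\Delta_J=m_J+\sum_{I\subset J,\ |I|=1}(\Delta_I-m_I)+\sum_{j\ge1}\ \sum_{I\subset J,\ |I|=2^j}(m_{I^-}+m_{I^+}-m_I).$$
Each sum over intervals of a fixed length is a martingale. Burkholder's inequality gives $\|\Delta_J\|_{L^p(\mathbf P)}\le C\Lambda^{14}|J|^{1/2}$. The oscillation over a unit interval obeys the same bound.

Now apply Markov's inequality and a union bound. Every interval under consideration is a union of $O(\Lambda^3)$ dyadic intervals and two pieces of length at most one. The transverse coordinates are Brownian, so (2) follows. ∎

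By Lemmas 2.3 and 2.7, $\mathfrak e^f(\tau)\le C\Lambda^{2/3}$ on $\mathcal G_\tau$. It is essential that this exponent is less than one. Combining the bound with (2.8), and using (2.9) on $\mathcal G_\tau^c$, we obtain
$$\|\mathfrak e^f_\ell(\tau)\|_p\le C_p(\log\tau)^{2/3}(N/\tau)^{\alpha/p}\qquad(p\ge q,\ \tau\ge N^{1/8}\text{ large}).\tag{2.10}$$

The next lemma shows that the influence can be large only if the density $\psi$ in (2.7) is concentrated. Put $\bar k(x)=|k(-x)|$. For a parameter $\theta\ge1$, define
$$S_r=\int_0^\theta\bar k*p_a*\psi_{r-a}\,da,\qquad U_r=\int_0^\theta\bar k*p_a*(b^2\psi)_{r-a}\,da.$$
Note that $\int_\theta^R\|U_r\|_{L^1}\,dr\le C\theta A^f_\ell(R)$.

**Lemma 2.8.** *On $\mathcal G_\tau$, for $\ell\le\tau$ and $2\theta\le r\le\tau^2\wedge(\Lambda^3/\kappa)$,*
$$\big|D_{-r,\cdot}\langle h^f(0),\mu_\ell\rangle\big|\le\sqrt{S_rU_r}+W_r,\qquad\|W_r\|_{L^2}^2\le C\Lambda^{20}\,r^{-1}\theta^{-1/2}.$$

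*Proof.* By (2.7),
$$\Phi_r=\int_0^\theta p_a*(b\psi)_{r-a}\,da+p_\theta*\Phi_{r-\theta}.$$
By Cauchy–Schwarz, the first term contributes at most $\sqrt{S_rU_r}$.

For the second, put $\theta_j=2^j\theta$ for as long as this is at most $r/2$, and let the next value be $\theta_J=r$. Then
$$p_\theta*\Phi_{r-\theta}=\sum_{j<J}p_{\theta_j}*\Gamma_j,\qquad\Gamma_j=\Phi_{r-\theta_j}-p_{\theta_{j+1}-\theta_j}*\Phi_{r-\theta_{j+1}}.$$
The function $\Gamma_j$ is the $x_1$-primitive of the difference between the densities of $Y_{r-\theta_j}$ and of $Y_{r-\theta_{j+1}}+B_{r-\theta_j}-B_{r-\theta_{j+1}}$. These two points have the same transverse component. So $\|\Gamma_j\|_{L^\infty}\le C/r$, and $\|\Gamma_j\|_{L^1}$ is at most their mean distance.

That distance is at most $C\Lambda^{20}\theta_j^{1/2}$ by Lemma 2.7(2), with part (1) controlling the exceptional event. Hence
$$\|\nabla p_{\theta_j}*\Gamma_j\|_{L^2}^2\le C\Lambda^{20}r^{-1}\theta_j^{-1/2}.$$
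Sum the norms over $j$ and use that $k$ is a divergence. ∎

### 2.3 The replacement lemma

Let $Z^f_\ell$ be $\langle h^f(0),\mu_\ell\rangle$ minus its median.

**Proposition 2.9.** *For all large $p$, and all large $\ell\ge N^{1/4}$,*
$$\|Z^f_\ell\|_{2p}^2\le C_p(\log\ell)^{-1/3}(N/\ell^2)^{\alpha/p}.$$

*Proof.* Put $\tau=\ell^2$, $\Lambda=\log\tau$, $Z=Z^f_\ell$ and $\mathsf n=(N/\ell^2)^{\alpha/p}$. For large $p$ we have $\ell^{-1/100}\le C\mathsf n/\Lambda$. By (2.9), the contribution of $\mathcal G_\tau^c$ to lags below $\tau^2$ is negligible, and we omit it.

*Step 1: the size of the derivative.* For dyadic $s\le\ell^2$, Lemmas 2.3 and 2.7 give, on $\mathcal G_\tau$,
$$\mathfrak e^f_\ell(s)\le C\ell^{-2}\big(s\Lambda^{2/3}+\sqrt s\,\Lambda^6\big).$$
So the lags below $\ell^{1.9}$ contribute at most $C\Lambda\ell^{-0.1}$ to $|DZ|^2_{\mathfrak H}$.

For $\frac12\ell^{1.9}\le s\le\ell^2$, apply this bound to $p-q\ge2\alpha$ of the factors in $\mathfrak e_\ell^f(s)^p$, and (2.10) to the other $q$. For $s\ge\ell^2$, apply (2.10) directly. In both cases
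$$\|\mathfrak e^f_\ell(s)\|_p\le C_p(\log s)^{2/3}\Big(\frac s{\ell^2}\wedge\frac{\ell^2}s\Big)^{\alpha/p}\mathsf n.$$
Summing over $s$ gives $\||DZ|_{\mathfrak H}^2\|_p\le C_p\Lambda^{2/3}\mathsf n$. The lags outside $I=[\ell^{1.9},\ell^{2.1}]$ contribute at most $C_p\mathsf n/\Lambda$. By (2.9), so do the lags in $I$ that exceed $\Lambda^3/\kappa$.

*Step 2: sparsity.* Take $\theta=\ell^{0.1}$ and set
$$\mathsf g(-r,y)=D_{-r,y}Z\ \mathbf 1\{r\in I,\ S_r(y)>\ell^{-2.3}\},\qquad\mathsf r=DZ-\mathsf g.$$
By Lemma 2.8, the part of $|\mathsf r|_{\mathfrak H}^2$ not covered by Step 1 is at most
$$C\ell^{-2.3}\,\theta A^f_\ell(\ell^{2.1})+C\Lambda^{21}\theta^{-1/2}\le C\Lambda^{21}\ell^{-0.05}.$$
Thus $\||\mathsf r|_{\mathfrak H}^2\|_p\le C_p\mathsf n/\Lambda$.

When $f=0$, we have $\mathbb E\psi_r=\mu_\ell*\nu_r\le\ell^{-d}$. For general $f$, the last bound in Lemma 2.2 therefore gives
$$\mathbb ES_r(y)\le C\theta\,\ell^{-9d/10}\le C\ell^{-2.6}.$$
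Hence $\mathbb P(\mathsf g(-r,y)\ne0)\le C\ell^{-0.3}$, and Lemma 1.4 completes the proof. ∎

**Lemma 2.10 (Replacement lemma).** *Let $T$ be large, with $N^{1/8}\le T\le1/\kappa$. Let $T^{-1/20}\le\delta\le\delta_T$. Put $\Lambda=\log T$ and $\ell=\delta^2\Lambda^{-20}\sqrt T$, and let $\pi$ be the supremum of $\mathbb P(|Z^f_\ell|>\delta^2)$ over all admissible pairs. Then, for every deterministic $C^1$ function $F$ and every ball $\mathcal B$ of radius $\sqrt T$,*
$$\mathbb P\Big(\sup_{\mathcal B}|P_{-T,0}F-\bar P_TF|>C\delta\|F\|_*\Big)\le(\Lambda/\delta)^C\pi+\text{negligible}.$$

*Proof.* Write $F$ as a difference of two functions monotone in $x_1$, and mollify them. We may then assume that $F$ is nondecreasing in $x_1$, takes values in $[0,1]$ and has bounded derivatives. We may also centre $\mathcal B$ at $0$.

Put $\theta=\delta^2\Lambda^{-40}T$, so that $\Lambda^{20}\sqrt\theta=\delta\sqrt T$ and $\ell=\delta\sqrt\theta$. Let $G=P_{-T,-\theta}F$ and $\bar G=\mathbb EG$.

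Apply Lemma 2.2 to the perturbation $\delta F$, translated in space and time. For each $y$, it shows that $\mu_\ell*G(y)$ is within $C\delta$ of a deterministic number, outside an event of probability $2\pi$. We may assume $\pi\le\delta$, so this number can be taken to be $\mu_\ell*\bar G(y)$. Both functions are $(C/\ell)$-Lipschitz. A union bound over a grid of mesh $\delta\ell$ gives
$$|\mu_\ell*G-\mu_\ell*\bar G|\le C\delta\quad\text{on }4\mathcal B,$$
outside an event of probability $(\Lambda/\delta)^C\pi$.

Suppose that this bound and $\mathcal G_T$ hold, and let $x\in\mathcal B$. Then
$$\begin{aligned}P_{-T,0}F(x)=\mathbf E_{0,x}G(Y_\theta)&\le\mathbf E\,G(x_1+\delta\sqrt T,\,x'+B'_\theta)+\delta\\&\le\mathbf E\,(\mu_\ell*G)(x_1+2\delta\sqrt T,\,x'+B'_\theta)+C\delta\\&\le\mathbf E\,(\mu_\ell*\bar G)(x_1,\,x'+B'_\theta)+C\delta.\end{aligned}$$
The first line uses the monotonicity of $G$ and Lemma 2.7. The second uses monotonicity again, and that a shift of size $O(\ell)$ changes $p'_\theta$ by $O(\delta)$ in $L^1$. The third uses the previous display and Lemma 2.4. The lower bound is symmetric.

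So $P_{-T,0}F$ is within $C\delta$ of a deterministic function on $\mathcal B$, outside an event of probability $\pi'=(\Lambda/\delta)^C\pi+\mathbb P(\mathcal G_T^c)$. If $\pi'\le\delta$, that function can be taken to be the mean $\bar P_TF$. In either case the probability in the statement is at most $\pi'/\delta$. ∎

Take $\delta=\delta_T$ and use Markov's inequality in Proposition 2.9. The factor $\delta^{-4p}\Lambda^{-p/3}$ equals $C_p\Lambda^{-p/12}$, and $p$ is arbitrary. Hence, for **every** $m$ and all large $T\le1/\kappa$,
$$\mathbb P\Big(\sup_{\mathcal B}|P_{-T,0}F-\bar P_TF|>C(\log T)^{-1/16}\|F\|_*\Big)\le C_m(\log T)^{-m}(N/T)^\alpha.\tag{2.11}$$
For $T\le N^{3/4}$ this is trivial, and for larger $T$ we have $\ell\ge N^{1/4}$, as required.

### 2.4 Proof of Theorem 2.5

We claim that, for large $\tau\ge N/2$ and $\Lambda=\log\tau$,
$$\mathbb E\big[(1\wedge\mathfrak e^f(\tau))^q\big]\le C\Lambda^{-1}(N/\tau)^\alpha.\tag{2.12}$$
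If $N$ were large, (2.12) would show that (2.8) holds with $N/2$ in place of $N$, contradicting minimality. So $N\le C$. Then (2.10) gives $\|\mathfrak e^f(\tau)\|_q\le C\Lambda^{2/3}\tau^{-1/C_*}$ for large $\tau$, and (2.9) covers the remaining $\tau$. Since $q=C_*\alpha$ is arbitrarily large, the theorem follows with $c_0=1/(2C_*)$.

If $2\tau>\Lambda^3/\kappa$, then (2.12) follows from (2.9). Assume the contrary, and work on $\mathcal G_\tau$. Let $\psi_r$ be the law of the perturbed characteristic from $(0,0)$. Up to negligible probability, the path stays until lag $2\tau$ in the ball $\mathcal B_*$ of radius $2\Lambda^{20}\sqrt\tau$ about the origin.

Let $M$ be the power of two in $[\Lambda^{44},2\Lambda^{44})$. Put $\tau_n=\tau M^{-n}$ for $1\le n\le n_*$, where $n_*$ is the last index with $\tau_n\ge\sqrt\tau$. Note that $2\tau_1\le1/\kappa$. Put $R_n=\Lambda^{21}\sqrt{\tau_n}$. Tile $\mathbb R^d$ by translates of $[-R_n,R_n]\times[-\sqrt{\tau_n},\sqrt{\tau_n}]^{d-1}$, called $n$-boxes, and set
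$$\mathfrak m_n=\tau_n^{-(d-1)/2}\max\big\{\psi_r(\mathsf b):\ \mathsf b\text{ an }n\text{-box},\ r\in\tau_n\mathbb Z\cap[\tfrac\tau2-4\tau_n,2\tau]\big\}.$$
Since $Y'$ is Brownian, $\mathfrak m_1\le C/\tau$.

*Step 1: from one scale to the next.* Fix an $(n+1)$-box $\mathsf b$ with centre $y$ that meets $\mathcal B_*$, and a lag $r$ as in the definition of $\mathfrak m_{n+1}$. Choose $r_*\in\tau_n\mathbb Z$ with $r-r_*\in[\tau_n,2\tau_n)$. This lag occurs in the definition of $\mathfrak m_n$.

Let $2^{J-1}=M$. Put $\theta_0=0$ and $\theta_j=2^{j-J}(r-r_*)$ for $1\le j\le J$. Let $F_0$ be a smooth cutoff equal to $1$ on $\mathsf b$ and supported in its double, with $\|F_0\|_*\le3$. Define
$$Q_j=P_{-r+\theta_{j-1},\,-r+\theta_j},\qquad F_j=\bar P_{\theta_j-\theta_{j-1}}F_{j-1},\qquad\mathsf v=\tau_{n+1}^{(d-1)/2}.$$
The functions $F_j$ are deterministic. Since transverse increments are Gaussian, for $j\ge1$,
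$$F_j+Q_j^fF_{j-1}+\int|\partial_1F_j|\,dx_1+\frac1{R_{n+1}}\int F_j\,dx_1\le C\mathsf v\,p'_{2\theta_j}(x'-y').\tag{2.13}$$
In particular $\|F_{j-1}\|_*\le C\mathsf v\,\theta_j^{-(d-1)/2}$. Suppose that, for every $j\le J$, the bound provided by (2.11) holds:
$$|Q_jF_{j-1}-F_j|\le C\Lambda^{-1/16}\,\mathsf v\,\theta_j^{-(d-1)/2}\quad\text{on }\mathcal B_*.\tag{2.14}$$
Then it also holds for $Q^f_j$. Indeed, $Q^f_j$ differs from $Q_j$ only if $T\ge\tau/4$, and in that case Lemma 2.2 applies with $\delta\le C\Lambda^{-1/16}$. The geometric mean of (2.13) and (2.14) is
$$|Q^f_jF_{j-1}-F_j|\le C\Lambda^{-1/32}\,\mathsf v\,p'_{4\theta_j}(x'-y')\quad\text{on }\mathcal B_*.\tag{2.15}$$

The function $F_J$ is also bounded by the right side of (2.15) with $j=J$. To see this, note that on each line $\sup F_J^2\le2\sup|\partial_1F_J|\int F_J\,dx_1$. By Lemma 2.4, (2.13) and $R_{n+1}\le\sqrt{\tau_n}/\Lambda$, this gives $F_J\le C\Lambda^{-1/2}\mathsf v\,\theta_J^{-(d-1)/2}$. Now take the geometric mean with (2.13).

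Let $E=\{|Y^1_{r_*}-y_1|\le R_n\}$. By Lemma 2.7 and the Markov property, up to negligible terms,
$$\begin{aligned}\psi_r(\mathsf b)\le\mathbf E^f[\mathbf 1_EF_0(Y_r)]&=\mathbf E^f\Big[\mathbf 1_E\Big(F_J(Y_{r_*})+\sum_{j=1}^J(Q^f_jF_{j-1}-F_j)(Y_{r-\theta_j})\Big)\Big]\\&\le CJ\Lambda^{-1/32}\,\mathsf v\ \mathbf E^f\big[\mathbf 1_E\,p'_{8\tau_n}(Y'_{r_*}-y')\big]\\&\le CJ\Lambda^{-1/32}\,\mathsf v\,\mathfrak m_n.\end{aligned}$$
In the second line we averaged (2.15) over the transverse Brownian increment. Since $J\le C\log\Lambda$, we conclude that if (2.14) holds for all $\mathsf b$, $r$ and $j$, then
$$\mathfrak m_{n+1}\le\tfrac12\Lambda^{-1/40}\mathfrak m_n+\tau^{-3}.$$

*Step 2: iteration.* Let $\mathcal E_n$ be the event that all the bounds (2.14) needed to pass from level $1$ to level $n$ hold, so that $\mathcal E_1$ is certain. It involves at most $M^{Cn}$ choices of boxes, lags, indices $j$ and balls covering $\mathcal B_*$. Each time length involved is at least $\tau M^{-n}\ge\sqrt\tau$. By (2.11), for some $C_1=C_1(d)$ and every $m$,
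$$\mathbb P(\mathcal E_n^c)\le C_m\Lambda^{-m+C_1\alpha n}(N/\tau)^\alpha.$$

On $\mathcal G_\tau\cap\mathcal E_n$ we have $\mathfrak m_n\le C\Lambda^{-(n-1)/40}/\tau$. The same bound holds for $\|\bar k*\psi_r\|_{L^\infty}$, for every $r\in[\tau/2,2\tau]$. To see this, condition at the lag $r_*$ as in Step 1, and use only the transverse Gaussian density and Lemma 2.7.

Now apply Lemma 2.8 with $\theta=\Lambda^{(n-1)/100}$. On $\mathcal G_\tau\cap\mathcal E_n$,
$$\mathfrak e^f(\tau)\le C\Lambda^{20}\big(\theta^2\Lambda^{-(n-1)/40}+\theta^{-1/2}\big)\le\Lambda^{21-n/200}=:\epsilon_n.$$

*Step 3: conclusion.* Decomposing according to the last $n$ for which $\mathcal E_n$ holds,
$$\mathbb E\big[(1\wedge\mathfrak e^f(\tau))^q\big]\le\mathbb P(\mathcal G_\tau^c)+\epsilon_{n_*}^q+C_m\Lambda^{-m}(N/\tau)^\alpha\sum_{n\ge1}(1\wedge\epsilon_n)^q\Lambda^{C_1\alpha(n+1)}.$$
We have $\epsilon_{n_*}\le\tau^{-c}$ for a universal $c>0$. Choose $C_*\ge800\,C_1$ so large that $\epsilon_{n_*}^q\le\tau^{-2\alpha}$. The last sum is then at most $\Lambda^{C\alpha}$. Taking $m\ge C\alpha+1$ proves (2.12). ∎

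We can now fix $\alpha$ and regard $N$ as a constant.

**Corollary 2.11.** *The fields $u$ and $\tilde h$ are tempered, and $|Dh(t,x)|_{\mathfrak H}$ has bounded moments, uniformly in $\kappa$. There is $c>0$ such that, for $2\le T\le1/\kappa$, every unit cube $\square$ and every ball $\mathcal B$ of radius $\sqrt T$,*
$$\mathbb E\sup_{x\in\square}\mathbf E_{t,x}\sup_{r\le T}|Y_r-x|^p\le C_p\big(\sqrt T\log^{20}T\big)^p,\tag{2.16}$$
$$\Big\|\sup_{\mathcal B}|P_{0,T}F-\bar P_TF|\Big\|_p\le C_pT^{-c}\|F\|_*.\tag{2.17}$$

*Proof.* The first assertions follow from Lemma 2.6 and Theorem 2.5. Estimate (2.16) follows from Lemma 2.7, since (2.9) gives polynomial moment bounds on the exceptional events.

For (2.17), use Lemma 2.3 for lags below $\ell$ and Theorem 2.5 for lags above $\ell$. By (1.5), $\|Z^f_\ell\|_p\le C_p\ell^{-c_0/2}$. Apply Lemma 2.10 with $\delta=T^{-c_0/20}$. Then $\ell\ge T^{1/3}$, and $\pi$ is negligible. ∎

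## 3 Convergence of Burgers to renormalised SHE

In this section $c>0$ depends only on $d$ and may decrease from line to line.

### 3.1 The stationary solution

**Lemma 3.1.** *Let $b,w$ be tempered and jointly stationary in space and time, with $\partial_tw=\frac12\Delta w-\partial_1(bw)$. Suppose that $\langle w(0),\rho_n\rangle\to0$ in probability, for some deterministic probability measures $\rho_n$. Then $w=0$.*

*Proof.* Let $G(y,x)>0$ be the transition density, from time $0$ to time $1$, of $dX=be_1\,dt+dB$. Tempered fields grow more slowly than any power, so duality gives $w(1,x)=\int G(y,x)w(0,y)\,dy$. By translation invariance,
$$\mathbb E|w(1,0)|\le\mathbb E\int G(y,0)|w(0,y)|\,dy=\mathbb E\Big[|w(0,0)|\int G(0,x)\,dx\Big]=\mathbb E|w(0,0)|.$$
Stationarity forces equality, so $w(0,\cdot)$ almost surely does not change sign. Hence $\mathbb E|w(0,0)|=\mathbb E|\langle w(0),\rho_n\rangle|\to0$. ∎

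Write $u^\kappa$ for the field of Section 2. By Corollary 2.11 and interior estimates, the family $(u^\kappa)$ is tight for local uniform convergence of all spatial derivatives. Since $u^\kappa=z+\partial_1\tilde h$, we also have $\|\langle u^\kappa(0),\mu_R\rangle\|_2\le C/R$.

Consider a joint limit in law $(u,u^*)$ of $(u^\kappa,u^{\kappa'})$ as $\kappa,\kappa'\to0$. Lemma 3.1 applies to $w=u-u^*$ and $b=(u+u^*)/2$, so $u=u^*$. Thus $u^\kappa$ converges in probability to a centred stationary solution $u$, which is an adapted function of $\xi$. The same lemma gives uniqueness.

From now on $\kappa=0$. The kernels $P_{s,t}$ converge together with the drifts. So (2.16), (2.17), the centring of $\nu_T$ and the entropy bound in Lemma 2.4 hold for all $T\geq2$.

The Malliavin derivatives are bounded in $L^p(\mathbb P;\mathfrak H)$ and converge pointwise in probability. Hence $\langle u(t),\phi\rangle\in\mathbb D^{1,p}$ for $\phi\in C_c^\infty$, and
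$$D_{s,y}\langle u(t),\phi\rangle=-\langle\partial_1\phi,P_{s,t}K_y\rangle,\qquad s<t.\tag{3.1}$$

### 3.2 The diffusivity

**Proposition 3.2.** *There is a matrix $\mathsf D$ with the properties stated in Theorem 1.2 such that the following holds. Let $\gamma_T$ be the centred Gaussian density of covariance $T\mathsf D$. If $T\geq1$, $\|F\|_*\le1$ and $|\nabla^nF|\le T^{-n/2}$ for $n=2,3$, then*
$$\|\bar P_TF-\gamma_T*F\|_\infty\le CT^{-c}.$$

*Proof.* Use the Markov property, (2.16), and (2.17) with large $p$ on polynomially many balls. This gives, for $T'\le T^2$,
$$\|\bar P_{T+T'}F-\bar P_{T'}\bar P_TF\|_\infty\le CT^{-c}\|F\|_*.\tag{3.2}$$
Apply (3.2) to $x_ix_j$, cut off at radius $T^{1/2+c/4}$. The covariance $\mathsf C(T)$ of $\nu_T$ then satisfies
$$\mathsf C(T+T')=\mathsf C(T)+\mathsf C(T')+O(T^{1-c/2}),\qquad T'\le T.$$
So $2^{-n}\mathsf C(2^n)$ converges geometrically to a matrix $\mathsf D$. Binary expansion of $T$ gives $\mathsf C(T)=T\mathsf D+O(T^{1-c/2})$.

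Let $n$ be an integer of the order of a small power of $T$. Since $\bar P$ contracts $\|\cdot\|_*$, (3.2) allows us to replace $\bar P_T$ by $(\bar P_{T/n})^n$, with error $Cn(T/n)^{-c}$. Now replace the factors one at a time by $\gamma_{T/n}$. By Taylor's formula and (2.16), the total error is at most
$$C(T/n)^{-c/2}+Cn^{-1/2}\log^{60}(2T).$$
This proves the estimate.

The transverse block of $\mathsf D$ is the identity. By lower semicontinuity and Lemma 2.4, $\mathrm{Ent}(\gamma_1|\gamma_1(\cdot+e_1))\le\frac12$. These two facts show that $\mathsf D$ is invertible and that $e_1\cdot\mathsf D^{-1}e_1\le1$. ∎

Put $\omega_T(x)=T^{-d/2}(1+|x|^2/T)^{-d}$. Call $F$ *$T$-regular* if
$$|\nabla^nF|\le CT^{-(d+n)/2}\quad(0\le n\le3),\qquad|\partial_1F(x)|\le\frac{C\omega_T(x)}{\sqrt T+|x|}.$$

**Lemma 3.3.** *Let $1\le T'\le T$ and $0\le r\le3T$. Then $\|\sup P_{0,r}\omega_{T'}/\omega_T\|_p\le C_pT^C$. If moreover $r\ge T-1$ and $F$ is $T$-regular, then*
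$$\Big\|\sup_x\frac{|P_{0,r}F-\gamma_r*F|}{\omega_T}\Big\|_p\le C_pT^{-c}.$$

*Proof.* Fix a small $a>0$. In the region $|x|\le T^{1/2+a}$ we have $\omega_T\ge C^{-1}T^{-d/2-2da}$. There the first bound is trivial, and the second follows from (2.17) and Proposition 3.2.

For $|x|\ge T^{1/2+a}$, let $\Xi=Y_r-x$. By (2.16) and a union bound over unit cubes,
$$\mathbf E_{r,x}(|\Xi|/|x|)^n\le\mathcal X_n\,(\sqrt T/|x|)^{n/2},$$
where $\mathcal X_n$ does not depend on $x$ and has bounded moments. Also,
$$\frac{|F(x+\Xi)-F(x_1,x'+\Xi')|}{\omega_T(x)}\le C\frac{|\Xi|}{|x|}+C\Big(\frac{|x|}{\sqrt T}\Big)^{2d}\mathbf 1_{|\Xi|>|x|/2}.$$
The expectation of the right side is at most $C(\mathcal X_1+\mathcal X_{4d+1})T^{-a/2}$. The same holds when $\Xi$ has law $\gamma_r$, and $\Xi'$ has the same law in both cases. This proves the second bound. The first follows from the same splitting and $\omega_{T'}\le T^{d/2}\omega_T$. ∎

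### 3.3 The effective noise

Fix $t$ and a bounded continuous function $\mu$. For $s\le t$, define $\psi(s)$ by $\langle\psi(s),F\rangle=\langle\mu,P_{s,t}F\rangle$. It solves
$$-\partial_s\psi=\tfrac12\Delta\psi+\partial_1(u\psi).\tag{3.3}$$

Fix $(s,y)$ and let $r=t-s>0$. Put $J=1\vee\lfloor\log_2(1+r)\rfloor$. Set $\theta_j=2^j-1$ for $j<J$ and $\theta_J=r$, and define
$$E_jF=P_{s+\theta_j,\,s+\theta_{j+1}}F-\gamma_{\theta_{j+1}-\theta_j}*F.$$
Telescoping gives
$$\langle\psi(s+\theta_i),F\rangle=\langle\mu,\gamma_{r-\theta_i}*F\rangle+\sum_{j=i}^{J-1}\big\langle\psi(s+\theta_{j+1}),E_j[\gamma_{\theta_j-\theta_i}*F]\big\rangle.\tag{3.4}$$
For $i\le j<J$, the function $\gamma_{\theta_j-\theta_i}*\omega_{2^i}$ is $2^j$-regular. So is $\gamma_{\theta_j}*K$, because $\int k=0$. Thus Lemma 3.3 applies to the corresponding error terms.

**Lemma 3.4.** *For $0\le i\le J$,*
$$\big\|\langle|\psi(s+\theta_i)|,\omega_{2^i}(\cdot-y)\rangle\big\|_p\le C_p\ \omega_{1+r}*|\mu|(y).$$

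*Proof.* We may assume $\mu\ge0$. Call the random variable $a_i$. Then $a_J$ is deterministic and comparable to $\omega_{1+r}*\mu(y)$. By (3.4) and Lemma 3.3,
$$a_i\le Ca_J+\sum_{j=i}^{J-1}\epsilon_ja_{j+1},\qquad\|\epsilon_j\|_p\le C_p2^{-cj}.$$
Let $n\le J$ be the first index with $\sum_{j\ge n}\epsilon_j\le\frac12$. Then $\mathbb P(n>j)\le C_p2^{-cjp}$ for every $p$, and $a_i\le2Ca_J$ for $i\ge n$.

On the event $\{n=j>i\}$, the first part of Lemma 3.3 bounds $a_i/a_j$ by a variable whose $L^{2p}$-norm is at most $C_p2^{Cj}$. Sum over $j$ using Hölder's inequality. ∎

With $i=0$ and the interior estimate, Lemma 3.4 shows that $\psi$ is tempered on $\{s\le t-2\}$, with bounds depending only on $\|\mu\|_\infty$.

Take $\mu\equiv1$, average $\psi$ over $t\in[T,2T]$, and let $\Psi$ be a weak limit point in $L^2(\mathbb P;L^2_{\rm loc})$ as $T\to\infty$. Then $\Psi$ is a nonnegative tempered solution of (3.3) with mean one. It is a translation-covariant function of $\xi$, since a time shift changes the average by $O(1/T)$. By the ergodic theorem its spatial average is almost surely $1$. By the strong maximum principle, $\Psi>0$.

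For compactly supported $\mu$, define
$$\mathcal R(s,y)=\langle\mu,P_{s,t}K_y-\gamma_r*K_y\rangle=\sum_{j<J}\big\langle\psi(s+\theta_{j+1}),E_j[\gamma_{\theta_j}*K_y]\big\rangle.\tag{3.5}$$
By Lemmas 3.3 and 3.4, the $j$-th term has $L^p$-norm at most $C_p2^{-cj}\,\omega_{1+r}*|\mu|(y)$. Taking $\theta_j=2^j-1$ for all $j$, we likewise define
$$\beta(s,y)=\sum_{j\ge0}\big\langle\Psi(s+\theta_{j+1}),E_j[\gamma_{\theta_j}*K_y]\big\rangle\in\mathbb R^d.$$
This series converges in every $L^p$, and $\beta$ is a stationary field.

**Proposition 3.5.** *Let $t=0$ and $\mu=\varphi(\cdot/L)$ with $\varphi\in C_c^\infty$. Put $\bar\psi(s)=\gamma_{-s}*\mu$. Then, as $L\to\infty$:*

1. *Let $\mathcal Q\subset(-\infty,0)\times\mathbb R^d$ be a compact box, and let $\zeta$ be an independent uniform point in $\mathcal Q_L=\{(L^2s,Ly):(s,y)\in\mathcal Q\}$. Then*
$$w_L:=\psi(\zeta+\cdot)-\bar\psi(\zeta)\,\Psi(\zeta+\cdot)\longrightarrow0$$
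*locally uniformly, in every $L^p$.*
2. *$\displaystyle\int_{-\infty}^0\!\int\|\mathcal R-\bar\psi\,\beta\|_2^2\,dy\,ds=o(L^{d+2})$.*

*Proof.* (1) The pairs $(u(\zeta+\cdot),w_L)$ have uniformly bounded local moments, and are tight by the interior estimate. Let $(u,w)$ be a limit in law. Then $w$ solves (3.3). The pair is stationary, because a fixed shift of $\zeta$ changes its law by $o(1)$ in total variation and changes $\bar\psi(\zeta)$ by $o(1)$.

Apply (3.4) with base time $s-\theta_i$. For fixed $i$ and large $L$, it gives
$$\big\|\langle\psi(s)-\bar\psi(s),\omega_{2^i}(\cdot-y)\rangle\big\|_1\le C2^{-ci},\qquad(s,y)\in\mathcal Q_L.$$
The function $\bar\psi(s,\cdot)$ is $(C/L)$-Lipschitz, and $\langle\Psi(0),\omega_{2^i}\rangle\to\int\omega_1$ in $L^1$. Hence $\langle w(0),\omega_{2^i}\rangle\to0$ in $L^1$ as $i\to\infty$. Lemma 3.1, with time reversed, gives $w=0$.

(2) By the bound following (3.5),
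$$\|\mathcal R(L^2s,Ly)\|_p+|\bar\psi(L^2s,Ly)|\le C_p\,\omega_{1-s}(y).\tag{3.6}$$
Since $d\ge3$, the right side is square integrable on $(-\infty,0)\times\mathbb R^d$. So it suffices to integrate over $\mathcal Q_L$.

The tails of the series for $\mathcal R$ and $\beta$ are uniformly small. For fixed $j$, the difference of the $j$-th terms at $\zeta$ is at most $\langle|w_L(\theta_{j+1})|,\omega_{2^j}\rangle$ times a variable with bounded moments. It tends to zero by (1). ∎

### 3.4 Convergence

*Proof of Theorem 1.2.* Existence and uniqueness were proved in Section 3.1, and the properties of $\mathsf D$ in Section 3.2. Define the stationary adapted fields
$$\bar\beta(s,y)=\mathbb E[\beta(s,y)\,|\,\mathcal F_s],\qquad\mathsf S=\bar\varrho+e_1\bar\beta^{\,T}.$$

*Step 1: the Gaussian limit.* Let $L=1/\varepsilon$, $\phi=\varphi(\cdot/L)$ and $r=L^2t-s$. By (3.1),
$$D_{s,y}\langle u(L^2t),\phi\rangle=\langle\gamma_r*\phi,k_y\rangle-L^{-1}\mathcal R(s,y),$$
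where $\mathcal R$ corresponds to $\mu=(\partial_1\varphi)(\cdot/L)$. The first term equals $-\bar\varrho^{\,T}\nabla\gamma_r*\phi(y)$, up to an error of squared $\mathfrak H$-norm $o(L^d)$. By Proposition 3.5 and the Clark–Ocone formula,
$$L^{-d/2}\langle u(L^2t),\phi\rangle=-L^{-1-d/2}\iint\mathsf V\Big(\frac s{L^2},\frac yL\Big)\cdot\mathsf S(s,y)\,\xi(ds,dy)+o(1)$$
in $L^2(\mathbb P)$, where $\mathsf V(s,\cdot)=\mathbf 1_{s<t}\nabla\gamma_{t-s}*\varphi$ is square integrable.

The same representation holds for linear combinations over several $(t_i,\varphi_i)$. By the mean ergodic theorem, the total quadratic variation of the stochastic integral converges in $L^1$ to
$$\iint\mathsf V\cdot\Sigma\mathsf V,\qquad\Sigma=\mathbb E[\mathsf S\mathsf S^T].$$
The central limit theorem for continuous martingales gives a Gaussian limit with this variance. It is the variance of the stationary solution of (1.3). By (1.5) and (3.6), all moments are bounded, so they converge too.

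*Step 2: the form of $\Sigma$.* In the setting of Step 1, two integrations by parts give
$$\mathbb E\mathcal R(s,y)=\big\langle(\nabla\varphi)(\cdot/L),\ \bar P_r\varrho(\cdot-y)-\gamma_r*\varrho(\cdot-y)\big\rangle.$$
By Proposition 3.2, this tends to zero uniformly for $r\in[L^2,2L^2]$. Comparison with Proposition 3.5(2) shows that $\mathbb E\beta=0$. Therefore
$$\Sigma=\bar\varrho\bar\varrho^{\,T}+\mathbb E|\bar\beta|^2\,e_1e_1^T.$$

*Step 3: positivity of the additional noise.* Suppose that $\bar\beta=0$. Take $\mu=\varphi(\cdot/L)$ with $\varphi\ge0$ and $\varphi\not\equiv0$. Let $\mathsf H$ be a weak $L^2$ limit point of $\langle\tilde h^\kappa(0),\mu\rangle$ as $\kappa\to0$. By (2.4), $D\mathsf H-\mathcal R$ is deterministic. By Proposition 3.5(2) and the Clark–Ocone formula, $\mathsf H$ then lies within $o(L^{1+d/2})$ of the first Wiener chaos, in $L^2(\mathbb P)$.

Choose a smooth unit vector $\mathsf e\in\mathfrak H$, supported in $(0,1)^{1+d}$, with $k*\mathsf e\not\equiv0$. Put
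$$X=2e^{-1/2}\cosh\xi(\mathsf e)-2.$$
By the Cameron–Martin theorem, $\mathbb E[FX]=\mathbb E\big[F(\xi+\mathsf e)+F(\xi-\mathsf e)-2F(\xi)\big]$.

The field $w=u(\xi+\mathsf e)-u(\xi)$ solves a linear equation with source $k*\mathsf e$. So it cannot vanish identically on a bounded open set $\mathcal C$ containing the support of that source. Hence
$$c_*:=\mathbb E\int_{\mathcal C}\Psi\,(w^2\wedge1)>0.$$

Let $X_i$ and $w_i$ be the translates of $X$ and $w$ by the lattice points $i$ of $[-2L^2,-L^2]\times[-L,L]^d$. For $\kappa>0$, apply (2.3) to the two opposite shifts of the noise and add. The linear terms cancel and the quadratic terms are negative. Letting $\kappa\to0$ and using Fatou's lemma,
$$-\mathbb E[\mathsf HX_i]\ge\tfrac12\,\mathbb E\int_{\mathcal C+i}\psi\,(w_i^2\wedge1).$$
By Proposition 3.5(1), the sum of the right sides is $\frac12c_*\sum_i\bar\psi(i)+o(L^{d+2})$. This is at least a positive multiple of $L^{d+2}$.

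On the other hand, the $X_i$ are independent, centred and orthogonal to the first chaos. Thus $\|\sum_iX_i\|_2\le CL^{1+d/2}$, and $\mathbb E[\mathsf H\sum_iX_i]=o(L^{d+2})$. This contradiction shows that $\mathbb E|\bar\beta|^2>0$.

Undoing the change of variables of Section 1.3 completes the proof. ∎

## Appendix A Some technical results

*Proof of Lemma 1.4.* Let $(\mathsf T_t)$ be the Ornstein–Uhlenbeck semigroup. For $F\in\mathbb D^{1,2}$,
$$\operatorname{Var}F=2\int_0^\infty e^{-2t}\,\mathbb E|\mathsf T_tDF|^2_{\mathfrak H}\,dt.$$
If $\mathbb P(G\ne0)\le\pi$, then hypercontractivity and Hölder's inequality give
$$\|\mathsf T_tG\|_2^2\le\|G\|^2_{1+e^{-2t}}\le\pi^{\tanh t}\|G\|_2^2.$$
Take $F=Z_\pm^p$, whose derivative is $\pm pZ_\pm^{p-1}(\mathsf g+\mathsf r)$. Since $F$ vanishes with probability at least $\frac12$, we have $\mathbb EF^2\le2\operatorname{Var}F$. Hence
$$\mathbb E|Z|^{2p}\le C_p\,\mathbb E\Big[|Z|^{2p-2}\Big(\frac{|\mathsf g|^2_{\mathfrak H}}{\log(1/\pi)}+|\mathsf r|^2_{\mathfrak H}\Big)\Big].$$
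Hölder's inequality concludes the proof. ∎

*Proof of Lemma 2.1.* Multiply $z$ by a smooth space-time cutoff that is bounded by one, with gradient bounded by one. Solve (2.2) with zero datum in the distant past. The maximum principle for $h$ and $\partial_1h$ gives a global classical solution, with $h\le0$.

Let $A=\mathbf E_{t,x}\int_0^\infty e^{-\kappa r}u^2\,dr$. Since $\mathcal Mh\ge\frac14u^2-z^2$,
$$\tfrac14A+|h(t,x)|\le\mathbf E_{t,x}\int_0^\infty e^{-\kappa r}z^2\,dr\le C_\kappa\mathcal Z^2\log([t,x]+A).$$
The last step uses Jensen's inequality and $\mathbf E|Y_r-x|\le C\sqrt r+e^{\kappa r/2}\sqrt{rA}$. Together with (2.5), this gives $|h|+|u|\le C_\kappa\mathcal Z^3\log[t,x]$, uniformly in the cutoff. Interior estimates allow us to remove the cutoff. The same argument constructs $h^f$, with additional bounded terms $f$ and $\partial_1f$ at time $-T$.

For two solutions in this class, (2.3) gives
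$$-\mathbf E^*_{t,x}\int_0^\infty e^{-\kappa r}u^*(z^*-z)\,dr\ \le\ (h^*-h)(t,x)\ \le\ -\mathbf E_{t,x}\int_0^\infty e^{-\kappa r}u\,(z^*-z)\,dr.$$
This gives uniqueness, adaptedness and translation covariance.

A Cameron–Martin shift changes $z$ by a function $\dot z$ that is bounded together with its spatial derivatives. By compactness and uniqueness, $u$ depends continuously on the shift. So the last display shows that $h$ is continuously differentiable along such shifts, and that its derivative solves $\mathcal M\dot h=-u\dot z$.

For $\dot z=\mathbf 1_{t>s}\,e^{-\kappa(t-s)}p_{t-s}*k_y$, the solution is the right side of (2.4). The computation in Lemma 2.3 uses only this formula, and shows that its $\mathfrak H$-norm has all moments for $\kappa>0$. Membership of $\mathbb D^{1,p}$ then follows from the characterisation of Gaussian Sobolev spaces by directional derivatives [Bog98, Section 5.7]. The proof for $h^f$ is the same. ∎
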